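# The range of the invariant for nuclear $\mathcal Z$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of an Elliott-type invariant for separable nuclear $\mathcal Z$-stable C\*-algebras with arbitrary ideal structure. The invariant consists of the cone of lower semicontinuous traces, the ideal-related $KK$-class, and a pairing between them. We show that the first two ingredients constrain each other only through the primitive ideal space, and that every pairing occurs. The UCT is not assumed. As an application we obtain an explicit K-theoretic description of the range for UCT algebras with finitely many ideals and finitely many extremal traces.

## 1. Introduction

Farah, Toms and Törnquist [12] ask two things of a classification of C\*-algebras: the invariant should determine the algebra, and its range should be known. They prove that the standard invariants are Borel computable, as are the regularity conditions in the Toms–Winter conjecture. That conjecture is now a theorem [11]. For simple nuclear $\mathcal Z$-stable algebras satisfying the UCT both demands have been met (see [3]). The range in that case was found by Elliott [7], Elliott and Rørdam [10], and Gong and Lin [16]. Our aim is to find the range with no assumption on the ideals.

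Without simplicity, two extreme cases are understood. Let $A$ be separable, nuclear and stable, and let $X=\operatorname{Prim}A$. By Kirchberg's theorem, proved in full by Gabe [13], the algebra $A\otimes\mathcal O_\infty$ is classified by the ideal-related theory $KK_X$. Let $\mathcal W$ be the Razak–Jacelon algebra. By the recent solution of Robert's problem [22], the algebra $A\otimes\mathcal W$ is classified by the cone $T(A)$ of lower semicontinuous traces. The first algebra forgets the traces of $A$, and the second forgets its K-theory. In which ways can the two be combined?

To a cone $T=T(D)$ and an algebra $Q$ with $\operatorname{Prim}Q=\operatorname{Prim}D=X$ we attach an abelian group $\operatorname{Pair}(Q,T)$ (Definition 3.8). It is built from $KK_X(Q,M(D\otimes\mathcal K\otimes\mathcal W))$, and it depends on $D$ only through $T$. The map $a\mapsto a\otimes1$ from $A$ to $M(A\otimes\mathcal W)$ defines a class $\rho_A\in\operatorname{Pair}(A,T(A))$, which refines the pairing of traces with $K_0$. Our main result is the following.

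**Theorem 1.1.** *Let $D$ and $Q$ be separable nuclear C\*-algebras with $\operatorname{Prim}D=\operatorname{Prim}Q=X$, and let $\rho\in\operatorname{Pair}(Q,T(D))$. Then there are*

1. *a separable, nuclear, stable, $\mathcal Z$-stable C\*-algebra $A$ with $\operatorname{Prim}A=X$,*
2. *an isomorphism of cones $\gamma\colon T(A)\to T(D)$ inducing the identity on $X$, and*
3. *an invertible element $\kappa\in KK_X(Q,A)$*

*such that $\rho_A\circ\kappa=\gamma_*\rho$.*

We check in the Appendix that $A$ is unique up to isomorphism, so this is the range of a complete invariant. The case $\rho=0$ already shows that the two extreme cases are independent.

**Corollary 1.2.** *Let $D$ and $Q$ be separable, nuclear and stable. There is a separable nuclear $A$ with $A\otimes\mathcal W\cong D\otimes\mathcal W$ and $A\otimes\mathcal O_\infty\cong Q\otimes\mathcal O_\infty$ if and only if $\operatorname{Prim}D$ and $\operatorname{Prim}Q$ are homeomorphic.*

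Suppose now that $X$ is finite, and that each simple subquotient $D_x$ has only finitely many extreme rays of densely finite traces. Choose one trace on each ray, for each $x$, and call the resulting set $\Lambda$. A trace $\tau\in\Lambda$ on $D_x$ extends to $D$ through the map $D\to M(D_x)$. Let $D(Y_\tau)$ be the largest ideal on which this extension is densely finite, modulo the ideal on which it vanishes.

**Theorem 1.3.** *In this situation, suppose that the ideals of $Q$ satisfy the UCT. Then*
$$\operatorname{Pair}(Q,T(D))\cong\bigoplus_{\tau\in\Lambda}\operatorname{Hom}\big(K_0(Q(Y_\tau)),\mathbb R\big).$$
*Consequently, for every choice of homomorphisms $r_\tau\colon K_0(Q(Y_\tau))\to\mathbb R$ there are $A,\gamma,\kappa$ as in (1)–(3) under which each $\tau$ induces $r_\tau$. These data determine $A$ up to isomorphism.*

The earlier range theorems for non-simple algebras that we know of concern special classes, beginning with AF algebras [6]. The closest work is that of Lin and Ng [19] on extensions by $\mathcal W$, continued in [15]. From it we take the idea that the multiplier algebra of a non-stable ideal records pairings with traces. We realize $\rho$ by an extension of a purely infinite algebra by a $\mathcal W$-stable one. That extension has too many ideals and traces, and we remove the surplus in an inductive limit.

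Two limitations should be stated. We take the cone to be that of some separable nuclear algebra, and do not axiomatize such cones. We also use the preprint [22], through Theorem 2.1.

Section 2 recalls the results we use. Section 3 constructs the pairing, Section 4 proves Theorem 1.1, and Section 5 treats finite ideal lattices. The Appendix deals with uniqueness.

## 2. Preliminaries

### 2.1. Traces and the algebra $\mathcal W$

Let $T(A)$ be the compact Hausdorff cone of all lower semicontinuous traces $A_+\to[0,\infty]$. The functor $T$ takes inductive limits to projective limits [9]. Each closed ideal gives a trace, zero on the ideal and infinite elsewhere. Through these traces, an isomorphism of cones induces a homeomorphism of primitive ideal spaces.

Put $d_\tau(a)=\lim_n\tau(a^{1/n})$, and write $\precsim$ for Cuntz subequivalence. The *finite ideal* of $\tau$ is the closed ideal generated by the elements of finite trace; $\tau$ is finite on its Pedersen ideal. We extend $\tau$ to $M(A)$ by $\tau(m)=\sup_n\tau(m^{1/2}e_nm^{1/2})$, where $(e_n)$ is an approximate unit. A *local unit* for $x$ is a positive contraction $a$ with $ax=xa=x$.

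The algebra $\mathcal W$ is simple, separable, nuclear, stably projectionless and $KK$-contractible [17]. It has a unique tracial state $\operatorname{tr}$, and $\mathcal W\cong\mathcal W\otimes\mathcal W\cong\mathcal W\otimes\mathcal Z$ [17, 21]. We need three further facts.

* **(W1)** For exact $A$, the map $\tau\mapsto\tau\otimes\operatorname{tr}$ identifies $T(A)$ with $T(A\otimes\mathcal W)$. In $A\otimes\mathcal W$ we have $a\precsim b$ if and only if $d_\tau(a)\le d_\tau(b)$ for all $\tau$ ([9] and [24, Theorem 5.1.2]).
* **(W2)** Countably generated Hilbert modules over $\mathcal W$, or over $C([0,1],\mathcal W)$, are isomorphic if all $d_\tau$ agree on them [25].
* **(W3)** $M(\mathcal W)/\mathcal W$ is simple and purely infinite [19].

By (W3) we may fix a unital subalgebra $E\subseteq M(\mathcal W)$ containing $\mathcal W$ with $E/\mathcal W\cong\mathcal O_\infty$. We also fix a nonzero positive $w\in\operatorname{Ped}(\mathcal W)$.

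A *$\mathcal W$-algebra* is an algebra $I=D\otimes\mathcal W$ with $D$ separable, nuclear and stable. We put $I^{(n)}=I\otimes\mathcal W^{\otimes n}$ and identify $T(I^{(n)})$ with $T(I)$. Fix isometries $s_n\in M(I)$ with $\sum s_ns_n^*=1$ strictly, and write $\bigoplus m_n=\sum s_nm_ns_n^*$.

**Theorem 2.1** ([22]). *Let $I$ and $J$ be $\mathcal W$-algebras and let $\gamma\colon T(J)\to T(I)$ be an isomorphism of cones.*

(a) *$\gamma$ is induced by an isomorphism $I\to J$.*

(b) *Any two $\ast$-homomorphisms $I\to J$ inducing $\gamma$ are approximately unitarily equivalent, with unitaries in $M(J)$.*

Part (a) is the main theorem of [22]. Part (b) is its uniqueness theorem, for a one-point parameter space.

**Lemma 2.2.** *There is a strictly continuous path of projections $\mathsf p\colon[0,1]\to M(\mathcal W)$ with $\operatorname{tr}\mathsf p(t)=t$.*

*Proof.* Let $b\in\mathcal W$ be a positive contraction whose distribution is Lebesgue measure. The functions $t\mapsto(b-1+t)_+$ and $t\mapsto(b-t)_+$ generate Hilbert modules over $C([0,1],\mathcal W)$ of dimensions $t$ and $1-t$. By (W2) their sum is isomorphic to $C([0,1],\mathcal W)$. Let $\mathsf p$ be the projection onto the first summand. ∎

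Put $\mathsf q_n=\mathsf p(2^{-n})$. By (W2), the unit of $M(\mathcal W)$ is a sum of $2^n$ projections equivalent to $\mathsf q_n$. Since $\mathsf p(0)=0$ and $\mathsf p(1)=1$, the formula $\mathsf h(e^{2\pi it})=t-\mathsf p(t)$ defines a self-adjoint contraction in $M(C(\mathbb T)\otimes\mathcal W)$.

For a positive contraction $x$ and a unitary $v$ in $M(I)$, functional calculus in the first variable gives elements $\mathsf p(x)$ and $\mathsf h(v)$ of $M(I\otimes\mathcal W)$. They satisfy
$$\tau(\mathsf p(x))=\tau(x),\qquad e^{2\pi i\mathsf h(v)}=v\otimes1.\tag{2.1}$$
If $a$ is a local unit for $x$, respectively for $v-1$, then $a\otimes1$ is one for $\mathsf p(x)$, respectively for $\mathsf h(v)$. If $x$ is a local unit for $y$, then $\mathsf p(x)$ is one for $y\otimes1$.

### 2.2. Ideal-related $KK$-theory

Throughout, $X$ is the primitive ideal space of a separable C\*-algebra. Following [13], an *$X$-algebra* is a C\*-algebra $B$ with an order-preserving map $U\mapsto B(U)$ from open sets to closed ideals. It is *continuous* if this map preserves all suprema and infima, and *tight* if it is an order isomorphism.

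In a continuous $X$-algebra $C$, each element $c$ has a smallest open set $U_c$ with $c\in C(U_c)$. A $\ast$-homomorphism $\varphi\colon C\to B$ is *$X$-full* if $\varphi(c)$ generates $B(U_c)$ for every $c$. We call $\varphi$ *infinite* if it factors through a separable $\mathcal O_\infty$-stable algebra. Such maps are strongly $\mathcal O_\infty$-stable in the sense of [13].

**Theorem 2.3.** *Let $C$ be a separable nuclear continuous $X$-algebra and $B$ a $\sigma$-unital $X$-algebra.*

(a) *Suppose $B$ is $\mathcal O_\infty$-stable, and each $B(U)$ is generated by the image of $D(U)$ under a fixed $\ast$-homomorphism from a tight $X$-algebra $D$. Then every class in $KK_X(C,B)$ is represented by an $X$-full $\ast$-homomorphism.*

(b) *The same conclusion holds whenever there is some infinite $X$-full map $C\to B$.*

(c) *If $\varphi,\psi\colon C\to B$ are infinite and $X$-full and have the same class, then $\varphi\oplus0$ and $\psi\oplus0$ are asymptotically unitarily equivalent.*

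(d) *A $KK_X$-equivalence between separable, nuclear, stable, $\mathcal O_\infty$-stable tight $X$-algebras lifts to an isomorphism.*

(e) *Suppose $B$ is separable, nuclear and continuous. An equivariant $\ast$-homomorphism $C\to B$ is a $KK_X$-equivalence if each $C(U)\to B(U)$ is a $KK$-equivalence.*

Parts (a), (c) and (d) are Theorems E, F and G of [13]. Part (b) is the general form of Theorem E described there after its statement. Part (e) combines [5] with [14]. In (c), after adding further zeros, the path of unitaries can be chosen to start at $1$.

## 3. The pairing

In this section $I=D\otimes\mathcal W$ is a $\mathcal W$-algebra and $X=\operatorname{Prim}I$. We make $M(I)$ an $X$-algebra and show that its $KK_X$-theory, after tensoring with $\mathcal W$, depends only on $T(I)$. Inequalities involving $\tau$ are meant for all $\tau\in T(I)$.

### 3.1. Small multipliers

For $d\in I_+$, consider those $m\in M(I)_+$ with the following property. For every $\varepsilon>0$ there are a positive $k$ in the closed ideal of $I$ generated by $d$ and an element $m'\in M(I)_+$ such that
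$$m\le k+m'+\varepsilon,\qquad\tau(m')\le\varepsilon\,\tau(d).$$
These elements form a closed, hereditary, unitarily invariant cone. It is therefore the positive part of a closed ideal $\mathcal N(d)$ of $M(I)$. If $\tau(d)\le C\tau(d')$ for a constant $C$, then $\mathcal N(d)\subseteq\mathcal N(d')$. Put
$$\mathcal R_I(U)=\overline{\bigcup\{\mathcal N(d):d\in\operatorname{Ped}(I(U))_+\}}.$$

Testing with the trace that vanishes on $I(U)$ and is infinite elsewhere gives $\mathcal R_I(U)\,I\subseteq I(U)$. Hence $\mathcal R_I(U)\cap I=I(U)$. The definition is intrinsic, so isomorphisms of $\mathcal W$-algebras preserve these ideals. For simple algebras, similar ideals are studied in [18].

We record one immediate consequence of the definition.

**(Sums)** Let $m_n\in\mathcal N(d)_+$ and $m_n'\in M(I)_+$ be bounded sequences. If $m_n\le m_n'+2^{-n}$ and $\tau(m_n')\le C2^{-n}\tau(d)$ for all large $n$, then $\bigoplus m_n\in\mathcal N(d)$.

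**Lemma 3.1.** *Let $m\in\mathcal N(d)_+$, $\delta>0$ and $z=(m-\delta)_+$.*

(a) *There is a constant $C$ with $d_\tau(z)\le C\tau(d)$.*

(b) *If $\eta>0$ and $(e_n)$ is an approximate unit of $I$, then $\tau(z^{1/2}(1-e_n)z^{1/2})\le\eta\,\tau(d)$ for all large $n$.*

*Proof.* Take $k$ and $m'$ for some $\varepsilon<\min(\delta/4,\eta/2)$, and replace $k$ by $(k-\varepsilon)_+$. Then $m-2\varepsilon\le k+m'$ and $d_\tau(k)\le C'\tau(d)$ for some $C'$. There is a positive contraction $g\in C^*(m)$ with $(m-\delta/2)_+=g(m-2\varepsilon)g$, so
$$z\le(m-\delta/2)_+\le gkg+gm'g.$$
Since $d_\tau(z)\le(2/\delta)\,\tau((m-\delta/2)_+)$, this gives (a). The trace in (b) is at most $\big(C'\|(1-e_n)^{1/2}gkg(1-e_n)^{1/2}\|+\varepsilon\big)\tau(d)$, and the norm tends to $0$. ∎

**Lemma 3.2.** *Let $d\in D_+$ have a local unit $a\in M(D)$, and let $q\in M(\mathcal W)$ be a nonzero projection. Every $m\in\mathcal N(d\otimes w)_+$ is a norm limit of elements*
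$$k+z_0^*(a\otimes q)z_0+z_1^*(a\otimes q)z_1,\qquad k\in I_+,\quad k\precsim m,\quad z_i\in M(I).$$

*Proof.* The spectrum of a strictly positive element of $q\mathcal Wq$ accumulates at $0$. Apply to this element functions with disjoint supports shrinking to $0$. We obtain nonzero orthogonal positive elements $w_1,w_2,\dots$ of $q\mathcal Wq$.

Fix $\delta>0$ and put $z=(m-\delta)_+$. Take an approximate unit $(e_n)$ of $I$, quasicentral for $z$, with $e_0=0$ and $e_{n+1}e_n=e_n$. Put $f_n=(e_{n+1}-e_n)^{1/2}$. After passing to a subsequence of $(e_n)$ we have $\|z-\sum f_nzf_n\|<\delta$, and by Lemma 3.1(b) also
$$d_\tau\big((f_nzf_n-\delta)_+\big)\le d_\tau(d\otimes w_n)\qquad(n\ge1).$$
By (W1) there are $x_n\in I$ with $x_n^*x_n=(f_nzf_n-2\delta)_+$ and with $x_nx_n^*$ in the hereditary subalgebra generated by $d\otimes w_n$.

Let $z_i$ be the sum of the $x_n$ with $n\ge1$ and $n\equiv i$ modulo $2$. The terms of each sum have orthogonal left supports and orthogonal right supports. On both sides the tails have local units tending strictly to $0$. Hence the sums converge strictly, and $(a\otimes q)z_i=z_i$. With $k=f_0zf_0$, the error is at most $6\delta$. ∎

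**Proposition 3.3.** *$\mathcal R_I(U)$ is the closed ideal of $M(I)$ generated by $D(U)\otimes1$.*

*Proof.* Let $d\in\operatorname{Ped}(D(U))_+$. Write $d\otimes1=d\otimes e+d\otimes(1-e)$, where $e\in\mathcal W$ is a positive contraction with $\operatorname{tr}(1-e)$ small. This shows that $d\otimes1\in\mathcal N(d\otimes w)$.

Conversely, let $h$ be strictly positive in $D(U)$. By minimality of the Pedersen ideal, each $d'\in\operatorname{Ped}(I(U))_+$ satisfies $\tau(d')\le C\tau((h-\delta)_+\otimes w)$ for some $C$ and $\delta$. Now apply Lemma 3.2 with $d=(h-\delta)_+$, $a\in D(U)$ and $q=1$. ∎

Since $\mathcal W\otimes\mathcal W\cong\mathcal W$, it follows that $m\mapsto m\otimes1$ sends $\mathcal R_I(U)$ into $\mathcal R_{I\otimes\mathcal W}(U)$.

From now on $M(I)$ carries the action $U\mapsto\mathcal R_I(U)$. The corona $\mathcal C(I)=M(I)/I$ carries its image under the quotient map $\pi$. By Proposition 3.3, the Busby map $\beta_D\colon D\otimes\mathcal O_\infty\to\mathcal C(I)$ of the extension $D\otimes E$ is $X$-full.

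### 3.2. Extensions

In this subsection $Q$ is a separable, nuclear, stable, $\mathcal O_\infty$-stable tight $X$-algebra.

**Lemma 3.4.** *Let $J$ be a separable nuclear ideal of an $X$-algebra $B$. Suppose that $J(U)=J\cap B(U)$ is a continuous action by $KK$-contractible ideals. Let $\mathcal E\subseteq Q\oplus B$ be the pullback of an equivariant $\ast$-homomorphism $Q\to B/J$, and put $\mathcal E(U)=\mathcal E\cap(Q(U)\oplus B(U))$. Then $\mathcal E$ is separable, nuclear and continuous, and $\mathcal E\to Q$ is a $KK_X$-equivalence.*

*Proof.* Each sequence $0\to J(U)\to\mathcal E(U)\to Q(U)\to0$ is exact. Two nested ideals of $\mathcal E$ are equal if they have the same intersection with $J$ and the same image in $Q$. So continuity passes from $J$ and $Q$ to $\mathcal E$. Now apply Theorem 2.3(e). ∎

An $X$-full map $\beta\colon Q\to\mathcal C(I)$ is injective, so its pullback is $\mathcal E_\beta=\pi^{-1}(\beta(Q))\subseteq M(I)$. Write $\iota_\beta\colon\mathcal E_\beta\to M(I)$ for the inclusion and $p_\beta\colon\mathcal E_\beta\to Q$ for the quotient map. We claim that
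$$\mathcal E_\beta(U)=\{m\in\mathcal E_\beta: mI\subseteq I(U)\}.\tag{3.1}$$
Suppose $mI\subseteq I(U)$, and let $V=U_{p_\beta(m)}$. By $X$-fullness, $D(V)\otimes1$ lies in the closed ideal generated by $m$ and $I$. Its image in $M(I/I(U))$ therefore lies in $(D/D(U))\otimes\mathcal W$. As $\mathcal W$ is non-unital, $V\subseteq U$. Thus $m$ differs from an element of $\mathcal E_\beta(U)$ by some $k\in I$ with $kI\subseteq I(U)$. This proves (3.1).

**Proposition 3.5.** *For every $x\in KK_X(Q,M(I))$ there is an $X$-full $\beta\colon Q\to\mathcal C(I)$ with $[\iota_\beta]=x\circ[p_\beta]$.*

*Proof.* Theorem 2.3(a) gives an $X$-full map $Q\to D\otimes\mathcal O_\infty$. Composing it with $\beta_D$ shows that Theorem 2.3(b) applies to $\mathcal C(I)$. Choose an $X$-full $\beta$ with $[\beta]=\pi_*x$, and put $y=[\iota_\beta]\circ[p_\beta]^{-1}$. Then $\pi_*y=\pi_*x$, and we must show $x=y$.

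The inclusion $M(I)\to M(I)\otimes\mathcal O_\infty$ is a $KK_X$-equivalence. By Theorem 2.3(a) and Proposition 3.3, $x$ and $y$ are represented by $X$-full maps $\varphi,\psi\colon Q\to M(I)\otimes\mathcal O_\infty$. Conjugate both by $s_1$, which amounts to adding zeros. By Theorem 2.3(c), their images in $\mathcal C(I)\otimes\mathcal O_\infty$ are now joined by an equivariant homotopy.

Together with $\varphi$ and $\psi$, this homotopy is an equivariant map $Q\to B/J$, where
$$B=C([0,1],M(I)\otimes\mathcal O_\infty),\qquad J=C_0((0,1),I\otimes\mathcal O_\infty).$$
Let $p\colon\mathcal E\to Q$ be its pullback. The map $\mathcal E\to B$ is an equivariant homotopy from $\varphi p$ to $\psi p$. By Lemma 3.4, $p$ is a $KK_X$-equivalence, so $x=y$. ∎

The next lemma uses a device that appears for the Calkin algebra in [23].

**Lemma 3.6.** *Let $C$ be separable, nuclear and continuous. Let $\beta,\beta'\colon C\to\mathcal C(I)$ be infinite $X$-full maps with the same class in $KK_X$. Then there are isometries $v,v'\in M(I)$ with $\operatorname{Ad}\pi(v)\circ\beta=\operatorname{Ad}\pi(v')\circ\beta'$.*

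*Proof.* Conjugate both maps by $\pi(s_1)$ and lift the path given by Theorem 2.3(c). We obtain unitaries $u_n\in M(I)$ with $\|u_{n+1}-u_n\|\to0$ and $\operatorname{Ad}\pi(u_n)\circ\beta\to\beta'$. Let $(c_j)$ be dense in $C$, and let $b_j,b_j'$ lift $\beta(c_j),\beta'(c_j)$.

Choose $f_n$ as in the proof of Lemma 3.2, from a quasicentral approximate unit. We can arrange that, for $n\ge1$, $f_n$ commutes to within $2^{-n}$ with $u_j,b_j,b_j'$ for $j\le n+1$, and
$$\|f_n(u_nb_ju_n^*-b_j')\|\le\|\pi(u_nb_ju_n^*-b_j')\|+2^{-n}\qquad(j\le n).$$
Put $u=\sum f_nu_nf_n$. We have $f_nf_k=0$ for $|n-k|>1$, and consecutive $u_n$ are asymptotically equal. Hence $\pi(u)$ is unitary, and modulo $I$,
$$ub_ju^*-b_j'\equiv\sum_nf_n(u_nb_ju_n^*-b_j')f_n\equiv0.$$
The unitary $\pi(u\oplus u^*\oplus1\oplus1\oplus\cdots)$ is homotopic to $1$, so it lifts to a unitary $\tilde u$. For the original maps, take $v=\tilde us_1^2$ and $v'=s_1^2$. ∎

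### 3.3. Dependence on the trace cone

Approximately inner automorphisms need not act trivially on $KK$-groups. In our situation they do, by an Eilenberg swindle whose terms have summable traces.

**Proposition 3.7.** *Let $C$ be a separable continuous $X$-algebra and let $\sigma,\sigma'\colon C\to M(I)$ be equivariant $\ast$-homomorphisms. Suppose that there are unitaries $u_n\in M(I)$ such that*

1. *$u_n\sigma(c)u_n^*\to\sigma'(c)$ strictly, for all $c\in C$;*
2. *$\|[u_lu_n^*,x]\|\to0$ as $l,n\to\infty$, for all $x\in I$.*

*Suppose also that $\tau\circ\sigma=\tau\circ\sigma'$ for all $\tau$. Then $[\sigma\otimes1]=[\sigma'\otimes1]$ in $KK_X(C,M(I\otimes\mathcal W))$.*

*Proof.* We work in $M(J)$, where $J=I\otimes\mathcal W$. Put $\psi=\sigma'\otimes1$ and $\psi_n=(\operatorname{Ad}u_n\circ\sigma)\otimes1$. For $s\in[0,1]$ put
$$\psi_{n,l,s}=\operatorname{Ad}\big(e^{2\pi is\,\mathsf h(u_lu_n^*)}\big)\circ\psi_n.$$
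By (2.1) this is a path from $\psi_n$ to $\psi_l$. It is Lipschitz in norm, uniformly in $n$ and $l$.

**Claim 1.** *$\psi_{n,l,s}(c)\to\psi(c)$ strictly as $n,l\to\infty$, uniformly in $s$.*

Let $v=u_lu_n^*$, $y=e^{-2\pi is\mathsf h}$, $x\in I$ and $b\in\mathcal W$. Approximate $y(1\otimes b)$ by a finite sum $\sum g_j\otimes b_j$ in $C(\mathbb T)\otimes\mathcal W$. By (1) and (2), for large $n$ and $l$,
$$\psi_n(c)\,y(v)(x\otimes b)\approx\sum_j\sigma'(c)x\,g_j(v)\otimes b_j\approx y(v)\,\psi(c)(x\otimes b).$$
The elements $y$ form a norm-compact set, so the estimate is uniform in $s$. This proves the claim.

**Claim 2.** *Let $y\in\mathcal N(d)$ be a positive contraction and let $\varepsilon>0$. Let $y'$ be a positive contraction with $\tau((y'-\delta)_+)=\tau((y-\delta)_+)$ for all $\tau$ and $\delta$. If $y'$ lies in a sufficiently small strict neighbourhood of $y$, then $(y'-y)^2\le m'+\varepsilon$ for some $0\le m'\le16$ with $\tau(m')\le\varepsilon\tau(d)$.*

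Put $z=(y-\delta)_+$ and $z'=(y'-\delta)_+$. By Lemma 3.1 we have $d_\tau(z)\le C\tau(d)$, and there is a positive contraction $e\in J$ with $\tau(z^{1/2}(1-e)z^{1/2})\le\eta\tau(d)$. For $y'$ strictly close to $y$ we have $\|(z'-z)e^{1/2}\|<\eta$. If $\tau(d)<\infty$, it follows that
$$\tau(e^{1/2}z'e^{1/2})\ge\tau\big((e^{1/2}ze^{1/2}-\eta)_+\big)\ge\tau(e^{1/2}ze^{1/2})-\eta C\tau(d).$$
Since $\tau(z')=\tau(z)<\infty$, we get $\tau(z'^{1/2}(1-e)z'^{1/2})\le\eta(1+C)\tau(d)$. Splitting $z'-z$ as $(z'-z)e+(z'-z)(1-e)$ gives
$$(y'-y)^2\le2\delta^2+4\eta^2+8(1-e)(z+z')(1-e).$$
Let $m'$ be the last term. Choosing first $\delta$ and then $\eta$ small proves the claim.

Let $(c_j)$ be dense in the positive contractions of $C$. Call $c=(c_j-2r)_+$, for rational $r>0$, a *test element* with label $V=U_{(c_j-r)_+}$. Both $\psi(c)$ and $\sigma(c)\otimes1$ lie in $\mathcal N(d)$ for some $d\in\operatorname{Ped}(J(V))_+$. For each open $U$, the test elements with label contained in $U$ are dense in the positive contractions of $C(U)$.

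By the two claims we may pass to a subsequence of $(u_n)$ with the following property. For the first $n$ test elements $c$ and all $s$, the conclusion of Claim 2 holds for $y=\psi(c)$, $y'=\psi_{n,n+1,s}(c)$ and $\varepsilon=2^{-n}$. Put
$$\Phi_s=\bigoplus_n\psi_{n,n+1,s},\qquad\Psi=\bigoplus_n\psi,\qquad\Delta_s=\Phi_s-\Psi.$$
By (Sums) and density, $\Delta_s(C(U))\subseteq\mathcal R_J(U)$ for every $U$.

Let $N$ be the C\*-algebra of all $m\in M(J)$ such that $\Psi(c)m$ and $m\Psi(c)$ lie in $\mathcal R_J(U)$ whenever $c\in C(U)$. It contains $s_1M(J)s_1^*$. It also contains $\Delta_s(C)$, because
$$\Psi(c)\Delta_s(c')=\Delta_s(cc')-\Delta_s(c)\Phi_s(c').$$
The algebras $\Psi(C)$ and $\Phi_s(C)$ and the shift $S=\sum s_{n+1}s_n^*$ act on $N$ as multipliers. Choose a separable subalgebra $N_0\subseteq N$ on which they still act, containing every $\Delta_s(C)$ as well as $s_1\psi(C)s_1^*$ and $s_1\psi_1(C)s_1^*$. Give it the action $U\mapsto N_0\cap\mathcal R_J(U)$.

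The pairs $(\Phi_s,\Psi)$ form a norm-continuous path of equivariant Cuntz pairs, so $[\Phi_0,\Psi]=[\Phi_1,\Psi]$ in $KK_X(C,N_0)$. On the other hand, $\Phi_0=s_1\psi_1s_1^*+S\Phi_1S^*$ and $\Psi=s_1\psi s_1^*+S\Psi S^*$. Hence
$$[\Phi_0,\Psi]=[s_1\psi_1s_1^*]-[s_1\psi s_1^*]+[\Phi_1,\Psi].$$
Cancel and push forward to $M(J)$. This gives $[\sigma\otimes1]=[\psi_1]=[\psi]$. ∎

**Definition 3.8.** For a separable $X$-algebra $Q$, put
$$\operatorname{Pair}(Q,I)=\varinjlim_nKK_X\big(Q,M(I^{(n)})\big),$$
the limit being taken along $m\mapsto m\otimes1$. For $A$ separable, nuclear and stable, $\rho_A\in\operatorname{Pair}(A,A\otimes\mathcal W)$ is the class of $a\mapsto a\otimes1$.

**Corollary 3.9.** *Let $Q$ be separable, nuclear and tight. The map $\operatorname{Pair}(Q,I)\to\operatorname{Pair}(Q,J)$ induced by an isomorphism $\theta\colon I\to J$ of $\mathcal W$-algebras depends only on $T(\theta)$.*

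*Proof.* We may replace $Q$ by the $KK_X$-equivalent algebra $Q\otimes\mathcal O_\infty\otimes\mathcal K$. It suffices to treat an automorphism $\theta$ with $T(\theta)=\mathrm{id}$. Replacing $I$ by $I^{(n)}$, we need only consider a class in $KK_X(Q,M(I))$. By Proposition 3.5 this class is $[\iota_\beta]\circ[p_\beta]^{-1}$ for some $\beta$. By Theorem 2.1(b), $\theta=\lim\operatorname{Ad}u_n$ on $I$. Apply Proposition 3.7 to $\iota_\beta$ and $\theta\iota_\beta$. ∎

By Theorem 2.1(a), every isomorphism of cones $\gamma\colon T(J)\to T(I)$ therefore induces a canonical isomorphism $\gamma_*\colon\operatorname{Pair}(Q,I)\to\operatorname{Pair}(Q,J)$. This justifies writing $\operatorname{Pair}(Q,T(D))$ for $\operatorname{Pair}(Q,D\otimes\mathcal K\otimes\mathcal W)$.

## 4. The range

*Proof of Theorem 1.1.* We may assume that $D$ is stable and that $Q$ is stable and $\mathcal O_\infty$-stable. Put $I=D\otimes\mathcal W$. Represent $\rho$ by $x\in KK_X(Q,M(I^{(l)}))$, and put $I_n=I^{(l+n)}$.

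We shall choose $X$-full maps $\beta_n\colon Q\to\mathcal C(I_n)$. Write $\mathcal E_n\subseteq M(I_n)$ for the associated extensions and $p_n\colon\mathcal E_n\to Q$ for the quotient maps, which are $KK_X$-equivalences. Proposition 3.5 gives $\beta_0$ with
$$[\iota_{\beta_0}]=x\circ[p_0].\tag{4.1}$$

**Claim 4.1.** *Given $\beta_n$, there are $\beta_{n+1}$ and an isometry $v\in M(I_{n+1})$ such that $\mu_n(m)=v(m\otimes1)v^*$ defines an $X$-full $KK_X$-equivalence $\mu_n\colon\mathcal E_n\to\mathcal E_{n+1}$.*

*Proof.* Define $\alpha\colon\mathcal E_n\to\mathcal C(I_{n+1})$ by $\alpha(m)=\pi(m\otimes1)$. By (3.1), the closed ideal of $M(I_{n+1})$ generated by $m\otimes1$ contains $I_n(U_m)\otimes1$. Proposition 3.3, with $I_n$ in the role of $D$, shows that $\alpha$ is $X$-full.

The map $\alpha$ factors through $(\mathcal E_n\otimes E)/(I_n\otimes\mathcal W)$. This algebra has the ideal $Q\otimes\mathcal W$, with quotient $\mathcal E_n\otimes\mathcal O_\infty$. It is therefore $\mathcal O_\infty$-stable [28], and $\alpha$ is infinite.

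By Theorem 2.3(a) and (b) there are $X$-full maps
$$j\colon\mathcal E_n\to Q,\quad[j]=[p_n],\qquad\beta'\colon Q\to\mathcal C(I_{n+1}),\quad[\beta']=[\alpha]\circ[p_n]^{-1}.$$
Then $\alpha$ and $\beta'j$ are infinite and $X$-full, and they have the same class. Lemma 3.6 gives isometries $v,v'$ with $\operatorname{Ad}\pi(v)\circ\alpha=\operatorname{Ad}\pi(v')\circ\beta'j$. Put $\beta_{n+1}=\operatorname{Ad}\pi(v')\circ\beta'$.

Now $\mu_n$ maps into $\mathcal E_{n+1}$, it is equivariant by (3.1), and $p_{n+1}\mu_n=j$. Hence it is a $KK_X$-equivalence. The ideal generated by $\mu_n(m)$ contains $I_{n+1}(U_m)$, and it maps onto $Q(U_m)$ because $j$ is $X$-full. So it equals $\mathcal E_{n+1}(U_m)$. ∎

Let $A_0=\varinjlim(\mathcal E_n,\mu_n)$ and $A_0(U)=\varinjlim\mathcal E_n(U)$. The algebra $A_0$ is separable and nuclear.

**Claim 4.2.** *$A_0$ is tight, and $\mathcal E_0\to A_0$ is a $KK_X$-equivalence.*

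*Proof.* By (3.1) the maps $\mathcal E_n/\mathcal E_n(U)\to\mathcal E_{n+1}/\mathcal E_{n+1}(U)$ are injective. Hence $A_0(U)\cap\mathcal E_n=\mathcal E_n(U)$, and $U\mapsto A_0(U)$ is an order embedding. It preserves suprema, since each $\mathcal E_n$ is continuous.

A closed ideal of $A_0$ is generated by its elements $m$ in $\bigcup\mathcal E_n$. By Claim 4.1 each such $m$ generates $A_0(U_m)$. So every closed ideal has the form $A_0(U)$.

By the Milnor sequence for nuclear inductive limits, each $\mathcal E_0(U)\to A_0(U)$ is a $KK$-equivalence. Now apply Theorem 2.3(e). ∎

**Claim 4.3.** *Restriction $T(A_0)\to T(I_0)$ is an isomorphism. On $\mathcal E_0\subseteq M(I_0)$, every trace of $A_0$ agrees with the canonical extension of its restriction to $I_0$.*

*Proof.* A trace on $I_0$ gives a trace on each $M(I_n)$. These traces are compatible with the maps $\mu_n$, so they define a trace on $A_0$. Thus restriction is surjective.

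Let $\sigma\in T(A_0)$. By Claim 4.2 its finite ideal is $A_0(F)$ for some open $F$. Let $\tau_n$ be the canonical extension of $\sigma|_{I_n}$ to $\mathcal E_n$. Then $\tau_n\le\sigma$. If $m\in\mathcal E_n$ is positive and not in $\mathcal E_n(F)$, then $mI_n\not\subseteq I_n(F)$ by (3.1). In that case $\tau_n(m)=\infty=\sigma(m)$.

On $\mathcal E_n(F)$ both traces are densely finite. Their difference on the Pedersen ideal extends to a densely finite lower semicontinuous trace, which vanishes on $I_n(F)$. It therefore comes from $Q(F)$. Since $Q(F)$ is $\mathcal O_\infty$-stable, it is zero. Hence $\sigma=\tau_n$ on $\mathcal E_n$.

In particular, for positive $k\in I_n$ we have $\tau_n(k)=\sigma(\mu_n(k))=\tau_{n+1}(k\otimes1)$. So $\tau_0$ determines every $\tau_n$, and hence $\sigma$. Restriction is thus a continuous linear bijection between compact Hausdorff cones. ∎

Put $A=A_0\otimes\mathcal Z\otimes\mathcal K$, and let $\nu\colon\mathcal E_0\to A$ be the map $m\mapsto m\otimes1\otimes e_{11}$. Then $\kappa=[\nu]\circ[p_0]^{-1}$ is invertible, and $\nu|_{I_0}$ induces an isomorphism $\gamma\colon T(A)\to T(I_0)=T(D)$. It remains to compute the pairing.

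By Theorem 2.1 there are an isomorphism $\theta\colon I_0\otimes\mathcal W\to A\otimes\mathcal W$ inducing $\gamma$ and unitaries $u_n$ with $\operatorname{Ad}u_n\circ(\nu\otimes\mathrm{id})\to\theta$ on $I_0\otimes\mathcal W$. For $m\in\mathcal E_0$ put
$$\sigma(m)=\nu(m)\otimes1,\qquad\sigma'(m)=\theta(m\otimes1).$$
For $y\in I_0\otimes\mathcal W$ we have
$$\lim_nu_n\sigma(m)u_n^*\,\theta(y)=\lim_nu_n(\nu\otimes\mathrm{id})\big((m\otimes1)y\big)u_n^*=\sigma'(m)\theta(y).$$
Since $\theta$ is onto, conditions (1) and (2) of Proposition 3.7 hold. The traces of $\sigma$ and $\sigma'$ agree by Claim 4.3. That proposition and (4.1) give
$$[a\mapsto a\otimes1\otimes1]\circ\kappa=(\theta\otimes\mathrm{id})_*(x\otimes1\otimes1).$$

Finally, identify $A\otimes\mathcal W$ with $(A\otimes\mathcal W)^{(l+1)}$ by an isomorphism $\mathcal W\cong\mathcal W^{\otimes(l+2)}$. This preserves traces and the map $a\mapsto a\otimes1$. It turns $\theta$ into an isomorphism $I^{(l+1)}\to(A\otimes\mathcal W)^{(l+1)}$, which induces $\gamma_*$ by Corollary 3.9. The last display now reads $\rho_A\circ\kappa=\gamma_*\rho$. ∎

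*Proof of Corollary 1.2.* Tensoring with $\mathcal W$ or $\mathcal O_\infty$ does not change the primitive ideal space, which gives necessity. For sufficiency, apply Theorem 1.1 with $\rho=0$, followed by Theorems 2.1(a) and 2.3(d). ∎

## 5. Finitely many idealsWe first show that the K-theory of $\mathcal R_I(U)$ is detected by traces. For simple algebras with continuous scale, compare [15, 19]. By Proposition 3.3, a trace that is densely finite on $I(U)$ is densely finite on $\mathcal R_I(U)$. It therefore pairs with $K_0(\mathcal R_I(U))$.

**Proposition 5.1.** *Let $I$ be a $\mathcal W$-algebra and let $U\subseteq\operatorname{Prim}I$ be compact and open.*

(a) *The map $K_1(\mathcal R_I(U))\to K_1(\mathcal R_{I^{(1)}}(U))$ is zero.*

(b) *If a class in $K_0(\mathcal R_I(U))$ is annihilated by every trace densely finite on $I(U)$, then it vanishes in $K_0(\mathcal R_{I^{(3)}}(U))$.*

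*Proof.* We absorb matrix algebras using the isometries $s_n$.

(a) Represent a class by a unitary $v$ such that $v-1$ has a local unit in $\mathcal R_I(U)$. Then $\mathsf h(v)\in\mathcal R_{I^{(1)}}(U)$, and $v\otimes1=e^{2\pi i\mathsf h(v)}$.

(b) Write the class as $[e]-[e_0]$, where $e_0$ is a scalar matrix. We may assume that the entries of $e-e_0$ have a local unit $a$, and that $a$ has a local unit in $\mathcal R_I(U)$. The projection $\mathsf p(a)\in\mathcal R_{I^{(1)}}(U)$ commutes with $e\otimes1$ and $e_0$, and acts as a unit on their difference. Cutting by it writes the class as $[p]-[p']$, with projections $p,p'\in\mathcal R_{I^{(1)}}(U)$. Rename $I^{(1)}$ as $I=D\otimes\mathcal W$.

Since $U$ is compact, $D(U)$ is generated by some $d=(h-\delta)_+$ with $h\in D(U)_+$. Then $\mathcal R_{I^{(n)}}(U)=\mathcal N(d\otimes w\otimes\dots\otimes w)$ for every $n$. Choose a local unit $a$ for $d$ which itself has a local unit in $D(U)$, and put $r=\mathsf p(a)\in\mathcal R_I(U)$. Then $\tau(r)$ is finite exactly when $\tau(d)$ is, that is, when $\tau$ is densely finite on $I(U)$. After adding $r$ to both projections we have $\tau(p)=\tau(p')$ for all $\tau$.

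Apply Lemma 3.2 to $p\otimes1$, with $(I,d\otimes w,r,\mathsf q_n)$ in place of $(D,d,a,q)$. The element $k$ in that lemma satisfies $d_\tau(k)\le\tau(p')$, so $k\precsim p'\otimes1$ by (W1). We suppress trailing factors $1$ from now on. With $b_n=(r\otimes\mathsf q_n)\oplus(r\otimes\mathsf q_n)$, we obtain projections $a_n$ such that
$$p\oplus a_n\sim p'\oplus b_n.$$
When $\tau(d)<\infty$ we may cancel traces. Hence $\tau(a_n),\tau(b_n)\le C2^{-n}\tau(d)$ for all $\tau$, with $C$ independent of $n$. Moreover
$$a_n\oplus b_{n+1}\oplus p\sim a_{n+1}\oplus b_n\oplus p.$$

Tensor this equivalence with $\mathsf q_n$ in a further copy of $M(\mathcal W)$, and apply it $2^n$ times. With $c_n=p\otimes\mathsf q_n$, we get
$$a_n\oplus b_{n+1}\oplus c_n\sim a_{n+1}\oplus b_n\oplus c_n.$$
By (Sums), the projections $\bigoplus a_n$, $\bigoplus b_n$ and $\bigoplus c_n$ lie in $\mathcal R_{I^{(2)}}(U)$. Summing the equivalences over $n\ge1$ and cancelling in $K_0$ gives $[a_1]=[b_1]$. Thus $[p]=[p']$. ∎

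*Proof of Theorem 1.3.* We may assume that $D$ is stable, and we put $I=D\otimes\mathcal W$. Let $\tau\in\Lambda$ be a trace on $D_{x(\tau)}$, extended to $D$. Write $D(F_\tau)$ for its finite ideal and $D(N_\tau)$ for its kernel. Then $N_\tau=X\setminus\overline{\{x(\tau)\}}$ and $Y_\tau=F_\tau\setminus N_\tau$. For open $U$ put
$$\Lambda(U)=\{\tau\in\Lambda:x(\tau)\in U\subseteq F_\tau\}.$$

The traces in $\Lambda(U)$ form a basis for the densely finite traces on $D(U)$. To see this, choose open sets $\emptyset=V_0\subset\dots\subset V_l=U$ with $V_i\setminus V_{i-1}=\{x_i\}$. A densely finite trace vanishing on $D(V_{i-1})$ induces a trace on $D_{x_i}$, and it dominates the canonical extension of that trace. The difference vanishes on $D(V_i)$. Induction gives spanning, and the triangular form of this decomposition gives independence.

If $a\in D(U)$ is a positive contraction with a local unit in $D(U)$, then $\mathsf p(a)\in\mathcal R_I(U)$ has trace $\tau(a)$. Hence $K_0(\mathcal R_{I^{(n)}}(U))\to\mathbb R^{\Lambda(U)}$ is onto for every $n$. By Proposition 5.1, its kernel and the $K_1$-group both die after three steps.

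A class in $\operatorname{Pair}(Q,I)$ induces a map from $K_0(Q(Y_\tau))$ to the $K_0$-group of $\mathcal R_{I^{(n)}}(F_\tau)/\mathcal R_{I^{(n)}}(N_\tau)$. On this quotient $\tau$ is densely finite. We obtain a natural homomorphism
$$\chi_Q\colon\operatorname{Pair}(Q,I)\to\bigoplus_{\tau\in\Lambda}\operatorname{Hom}\big(K_0(Q(Y_\tau)),\mathbb R\big),$$
defined for every separable continuous $X$-algebra $Q$.

Finitely many ideals generate a finite lattice. So all $X$-algebras are C\*-algebras over one larger finite space in the sense of [20], with the same Kasparov cycles. A nonseparable second variable is handled as the limit of its separable subalgebras. Hence both sides of $\chi$ have six-term sequences for equivariantly semisplit extensions; on the right we use that $\mathbb R$ is divisible.

Let $U_x$ be the smallest open neighbourhood of $x$. Let $i_xB$ be the algebra $B$ with $(i_xB)(U)=B$ if $x\in U$, and $0$ otherwise. Then $Q$ has a finite filtration with subquotients $i_xQ_x$, and each $Q_x$ satisfies the UCT. The extensions in this filtration are equivariantly semisplit, by completely positive lifts $Q_x\to Q(U_x)$. By the five lemma it suffices to treat $i_xB$, with $B$ satisfying the UCT. The UCT and the computation above give
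$$\operatorname{Pair}(i_xB,I)=\varinjlim_nKK\big(B,\mathcal R_{I^{(n)}}(U_x)\big)=\operatorname{Hom}\big(K_0(B),\mathbb R^{\Lambda(U_x)}\big).$$
Since $\tau\in\Lambda(U_x)$ if and only if $x\in Y_\tau$, this says that $\chi_{i_xB}$ is bijective.

The map $\chi$ commutes with $\gamma_*$, and $\chi_A(\rho_A)$ is the family of the usual pairings of the traces $\tau$ with $K_0(A(Y_\tau))$. The remaining assertions follow from Theorem 1.1 and Proposition A.3. ∎

## Appendix. Uniqueness

We show that the algebra in Theorem 1.1 is determined by its data. The algebra $E$ is nuclear, and the inclusion $\mathbb C\to E$ is a $KK$-equivalence. It has a unique tracial state, which is faithful and has GNS closure the hyperfinite II$_1$ factor $R$. By [3, Corollary C] there is a unital embedding $r\colon E\to\mathcal Z$. Fix a free ultrafilter $\omega$.

We use the following consequence of the Elliott–Kucerovsky theorem [8] and the $\mathcal Z$-stable $KK$-uniqueness theorem (see [3, Section 5] for both).

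**(U)** *Let $J$ be a stable ideal of a separable unital C\*-algebra $N$. Let $\pi_0,\pi_1\colon E\to N$ be unital full $\ast$-homomorphisms that agree modulo $J$. If $[\pi_0,\pi_1]=0$ in $KK(E,J)$, then $\pi_0\otimes1$ and $\pi_1\otimes1$ are approximately unitarily equivalent in $N\otimes\mathcal Z$.*

Here *full* means that each nonzero element has full image. To derive (U), note that the maps $(\pi_i\otimes1)\oplus0$ are absorbing, apply $KK$-uniqueness, and compress to the first corner. The hypothesis on $KK$ is automatic for $E$, because the two maps agree on $\mathbb C$.

The first lemma follows Schafhauser's trace-kernel method [27].

**Lemma A.1.** *If $\varphi\colon E\to C$ is unital and full, then $\varphi\otimes1$ and $1\otimes r$ are approximately unitarily equivalent in $C\otimes\mathcal Z$.*

*Proof.* Regard $F=E\otimes\mathcal Z$ as a subalgebra of $C\otimes\mathcal Z$, and let $\tau$ be its unique tracial state. Every nonzero element of $F$ is full in $C\otimes\mathcal Z$. So a quasitrace that is finite on one such element is bounded, and restricts to a multiple of $\tau$. By [26],
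$$a,b\in F_+,\quad d_\tau(a)<d_\tau(b)\quad\Longrightarrow\quad a\precsim b\text{ in }C\otimes\mathcal Z.\tag{A.1}$$

Let $J\subseteq F_\omega$ be the trace-kernel ideal, so that $F_\omega/J\cong R^\omega$. By Connes' theorem [4], $\pi_0=\varphi\otimes1$ agrees modulo $J$ with a unitary conjugate $\pi_1$ of $1\otimes r$. Let $J'$ be the hereditary subalgebra of $(C\otimes\mathcal Z)_\omega$ generated by $J$. It is an ideal of $N'=F_\omega+J'$.

Let $e\in J_+$, $g\in(F_\omega)_+\setminus J$ and $\varepsilon>0$. We claim that there is $z\in J'$ with $z^*z=(e-\varepsilon)_+$ and $f(g)z=z$ for some $f\in C_0(0,\infty)$. Choose $\delta>0$ with $(g-\delta)_+\notin J$. By Kaplansky's theorem there are positive contractions $b_n$ in the hereditary subalgebras of $F$ generated by $(g_n-\delta)_+$ such that, along $\omega$,
$$\tau(b_n)\to0,\qquad d_\tau((b_n-\tfrac12)_+)>d_\tau((e_n-\tfrac\varepsilon2)_+).$$
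By (A.1) there are $z_n$ with $z_n^*z_n=(e_n-\varepsilon)_+$ and $z_nz_n^*$ in the hereditary subalgebra generated by $(b_n-\frac12)_+$. The sequence $z=(z_n)$ proves the claim.

We apply the claim twice. First suppose that $y\in J'_+$ has a local unit $e'\in J$; such $y$ are dense in $J'_+$. Taking $e=2e'$, $\varepsilon=1$ and $g=1-e'$, we find that $zyz^*\in J'$ is equivalent and orthogonal to $y$. This is the Hjelmborg–Rørdam criterion for stability [29].

Next let $g=\pi_i(x)$ with $x\in E_+$ nonzero. Since $R^\omega$ is simple, $1=\sum c_j^*gc_j+k$ with $c_j\in F_\omega$ and $k\in J$. By the claim, $(|k|-\frac12)_+$ lies in the ideal of $N'$ generated by $g$. Thus $g$ is full in $N'$.

Closing under countably many witnesses gives a separable unital $N\subseteq N'$ containing both $\pi_i(E)$, such that the $\pi_i$ are full in $N$ and $N\cap J'$ is stable. By (U) our two maps are approximately unitarily equivalent in $C\otimes\mathcal Z\otimes\mathcal Z$. The last factor can be removed because $\mathcal Z$ is strongly self-absorbing [28]. ∎

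**Lemma A.2.** *Let $A$ and $B$ be separable, stable and $\mathcal Z$-stable. If some isomorphism $\Theta\colon B\otimes E\to A\otimes E$ maps $B\otimes\mathcal W$ onto $A\otimes\mathcal W$, then $A\cong B$.*

*Proof.* Put $\Psi=(\mathrm{id}\otimes r)\Theta$ and $\psi(b)=\Psi(b\otimes1)$. Let $C$ be the quotient of $M(A\otimes\mathcal Z)_\omega\cap\psi(B)'$ by the annihilator of $\psi(B)$. Define $\varphi\colon E\to C$ by $\varphi(x)=\Psi(1\otimes x)$. We show that $\varphi(w)$ is full. Since every nonzero ideal of $E$ contains $\mathcal W$, it follows that $\varphi$ is full.

Let $(e_n)$ be an approximate unit of $\mathcal W$, quasicentral for $E$. Then $f=(r(e_n))\in\mathcal Z_\omega\cap r(E)'$ has trace $1$. Matui and Sato's property (SI), in the form [1, Lemma 4.4], gives $s\in\mathcal Z_\omega\cap r(E)'$ with $fs=s$ and $s^*s=1-f$. As $\psi(B)\subseteq A\otimes r(E)$, both $1\otimes f$ and $1\otimes s$ define elements of $C$. So $1\otimes f$ is full in $C$.

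The elements $(1\otimes e_n)\Theta(b\otimes1)$ lie in $\Theta(B\otimes\mathcal W)$. Hence, if $m_n\to\infty$ fast enough, $g=(\Psi(1\otimes e_{m_n}))_n$ satisfies $g(1\otimes f)=1\otimes f$ in $C$. By (W1), the sequence $(e_{m_n})_n$ lies in the ideal of $E_\omega$ generated by $w$. Thus $g$, and with it $1\otimes f$, lies in the ideal generated by $\varphi(w)$.

By Lemma A.1, the maps $b\otimes x\mapsto\Psi(b\otimes x)\otimes1$ and $b\otimes x\mapsto\psi(b)\otimes r(x)$ are approximately Murray–von Neumann equivalent. Since $A$ is stable, they are approximately unitarily equivalent. Put $\psi'(a)=(\mathrm{id}\otimes r)\Theta^{-1}(a\otimes1)$. Evaluating the two maps at $\Theta^{-1}(a\otimes1)$ shows that $(\psi\otimes\mathrm{id})\psi'$ is approximately unitarily equivalent to $a\mapsto a\otimes1\otimes1$.

The same holds with $A$ and $B$ interchanged. The first-factor embeddings into $A\otimes\mathcal Z$ and $B\otimes\mathcal Z$ are approximately unitarily equivalent to isomorphisms [28]. Elliott's intertwining argument now gives $A\cong B$. ∎

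**Proposition A.3.** *Let $A$ and $B$ be separable, nuclear, stable and $\mathcal Z$-stable. Let $\gamma\colon T(B)\to T(A)$ be an isomorphism, and use it to identify both primitive ideal spaces with $X$. If $\gamma_*\rho_A=\rho_B\circ\kappa$ for some invertible $\kappa\in KK_X(A,B)$, then $A\cong B$.*

*Proof.* The equality holds at a finite stage of the limit in Definition 3.8. Since $\mathcal W^{\otimes n}\cong\mathcal W$, we may identify $A\otimes\mathcal W$ and $B\otimes\mathcal W$ with a single algebra $I$ so that it holds in $KK_X(A,M(I))$. Lift $\kappa$ to an isomorphism $\lambda\colon A\otimes\mathcal O_\infty\to B\otimes\mathcal O_\infty$. The Busby maps $\beta_A$ and $\beta_B\lambda$ are then $X$-full and have the same class. By Lemma 3.6 there are isometries $v,v'$ with
$$I+v(A\otimes E)v^*=I+v'(B\otimes E)v'^*.$$
Both $A\otimes E$ and $B\otimes E$ are thus stable full corners of this algebra. Brown's theorem [2] gives an isomorphism between them which preserves the ideal $I$. Apply Lemma A.2. ∎
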